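# HOMOTOPY TYPES OF STRONG SYMPLECTIC FOLIATIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A **strong symplectic foliation** is a regular Poisson structure of corank one whose leafwise symplectic form extends to a closed 2-form. These structures are integrable by symplectic groupoids, and they have been proposed as the higher-dimensional counterpart of taut foliations of 3-manifolds. It has been conjectured that a closed manifold carrying one is never simply connected.

We disprove this conjecture and show that there is no homotopical restriction at all below the middle dimension. Every codimension one foliation of a closed manifold without invariant transverse measure is reproduced, with its holonomy and with the homotopy of its leaves below degree $n$, by a leafwise exact Poisson structure on a closed $(2n+1)$-manifold. Moreover, every closed almost contact $(2n+1)$-manifold is the image of such a Poisson manifold by an $n$-connected tangential map of degree one.

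## 1. Introduction

A **regular Poisson structure** $\Lambda$ consists of a foliation $\mathcal F$ and a leafwise symplectic form $\sigma$. Alcalde Cuesta and Hector [AH] build its symplectic integration from two data: the homotopy groupoid $\Pi_1(\mathcal F)$, and the transverse derivative $d_1[\Lambda]$ of the class $[\Lambda]=[\sigma]\in H^2(\mathcal F)$. The general integrability criterion was later found by Crainic and Fernandes [CF]. An existence question remains: which foliations, and which closed manifolds, occur when the obstruction class vanishes?

In corank one, $d_1[\Lambda]=0$ means that $\sigma$ extends to a closed 2-form. One then speaks of a **strong symplectic** (or 2-calibrated) **foliation**. Such a structure is always integrable [DH]. The following is known.

1) In dimension three these are the taut foliations, and Novikov's theorem [No] forces the fundamental group to be infinite. In higher dimensions tautness alone imposes no such restriction [Me].

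2) Strong symplectic foliations retain some rigidity. Each has the transverse geometry of a taut foliation of a 3-manifold ([MT2], [MPP]), and holomorphic curves obstruct Lagrangian vanishing cycles [GNT].

3) Venugopalan [Ve] found a five-dimensional example with a contractible closed transversal. She conjectured that a closed manifold with a strong symplectic foliation nevertheless **cannot be simply connected**. Mitsumatsu's symplectic foliation of $S^5$ [Mi] is not strong.

We shall realize arbitrary homotopy types under the more restrictive condition $[\Lambda]=0$. Examples with $[\Lambda]=0$ exist on the solvmanifolds studied in [MNW]. The useful feature of this condition is that the prequantum line bundle is trivial. Donaldson's construction [Do] then produces symplectic hypersurfaces both in a class and in its opposite.

The technical part of the paper is an amalgamation theorem. It is a substitute for Gompf's sum [Go] along submanifolds of large codimension, and it is proved in the last section.

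### 1.1. Results

Foliations are smooth, of codimension one and transversely oriented. An **exact Poisson manifold** is a closed foliated manifold with a 1-form $\lambda$ such that $d\lambda$ is symplectic on the leaves. In particular it is a strong symplectic foliation. A map is **$j$-connected** if it is bijective on $\pi_i$ for $i<j$ and surjective on $\pi_j$.

An exact Poisson manifold of dimension $2n+1$ has no invariant transverse measure, since the associated closed current would be positive on the exact form $(d\lambda)^n$. This turns out to be the only constraint.

**Theorem 1.** *Let $(M,\mathcal F)$ be a closed foliated manifold, of any dimension, without invariant transverse measure. Let $\xi$ be a complex vector bundle on $M$, and let $n\ge1$. There are an exact Poisson manifold $Z$ of dimension $2n+1$ and a smooth map $f\colon Z\to M$ transverse to $\mathcal F$ such that*

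*i) the characteristic foliation of $Z$ is $f^*\mathcal F$;*

*ii) $f^{-1}(L)\to L$ is $n$-connected for every leaf $L$;*

*iii) the tangent bundle of $f^*\mathcal F$ is stably isomorphic to $f^*\xi$ as a complex bundle.*

**Corollary 2.** *Let $B$ be a finite connected complex, $\xi$ a complex vector bundle on $B$, and $n\ge1$. There is an exact Poisson manifold of dimension $2n+1$, with dense leaves, and an $n$-connected map from it to $B$ under which $\xi$ pulls back stably to the leafwise tangent bundle.*

Thus, in every dimension $2n+1\geq5$, strong symplectic foliations exist on some closed $(n-1)$-connected manifolds, and every finitely presented group occurs as a fundamental group. **The conjecture of [Ve] is therefore false in all these dimensions.**

The theorem also determines the groupoids from which these structures are integrated.

**Corollary 3.** *Let $n\geq2$, and let $\mathcal F$ be a foliation of a closed manifold. Then $\Pi_1(\mathcal F)$ is Morita equivalent to the homotopy groupoid of an exact Poisson manifold of dimension $2n+1$ if and only if $\mathcal F$ has no invariant transverse measure.*

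By [AH], the universal integration of that Poisson manifold is Hausdorff exactly when $\Pi_1(\mathcal F)$ is. It is not Hausdorff in the simply connected examples, because these have non-trivial vanishing cycles [No].

A cooriented Poisson structure of corank one defines an **almost contact structure**, that is, a cooriented hyperplane field with a complex structure. The last result is a converse up to the middle dimension. It may be compared with the symplectic domination theorem of Fine and Panov [FP].

**Theorem 4.** *Let $(M,\xi)$ be a closed connected almost contact manifold of dimension $2n+1\ge3$. There are an exact Poisson manifold $Z$ of the same dimension and an $n$-connected map $f\colon Z\to M$ of degree one such that the leafwise tangent bundle of $Z$ is stably isomorphic to $f^*\xi$.*

By duality, $f$ is a homology isomorphism outside the degrees $n$ and $n+1$. We do not control its kernel in these two degrees. In particular we do not prove that $M$ itself, even when it is a sphere, carries a strong symplectic foliation.

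## 2. Exact Poisson manifolds

This section fixes the terminology and states the results of approximately holomorphic geometry that will be used.

### 2.1. Morphisms

A **morphism** $f\colon X\to Y$ of foliated manifolds is a continuous map which pulls back the local submersions defining the cooriented foliation of $Y$ to such submersions for $X$. It can be smoothed by a homotopy along the leaves. It is **leafwise $j$-connected** if $f^{-1}(L)\to L$ is $j$-connected for each leaf $L$, with the leaf topologies. For $j\ge1$ it then induces an equivalence of holonomy pseudogroups. For $j\geq2$ it induces a Morita equivalence of homotopy groupoids.

**Lemma 2.1.** *A leafwise $j$-connected morphism is $j$-connected.*

**Proof.** Consider the space of pairs $(x,\gamma)$, where $\gamma$ is a leafwise path starting at $f(x)$. It retracts by deformation onto $X$. The end point of $\gamma$ defines a Serre microfibration onto $Y$. Its fibres are the leafwise homotopy fibres of $f$, hence are $(j-1)$-connected. Such a microfibration is $j$-connected [GR, Proposition 2.6]. $\Box$

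We use freely the fact that a map of homotopy pushouts is $j$-connected when it is so on each piece.

### 2.2. Transversals

The **rank** of an exact Poisson manifold $(Y,\lambda)$ is the dimension of its leaves. We write $T_{\mathcal F}Y$ for the leafwise tangent bundle, with a compatible complex structure. We call $Y$ **framed** if this bundle is stably trivial.

A **Poisson transversal** is a closed submanifold $K$, transverse to the foliation, which meets the leaves in symplectic submanifolds. It is again an exact Poisson manifold. Suppose that its normal bundle is trivialized. Moser's argument along the leaves identifies a neighbourhood of $K$ with the product of $K$ and a ball in $\mathbb C^r$. After adding to $\lambda$ an exact form and a form vanishing on the leaves, one has there
$$\lambda=\lambda|_K+\lambda_0,\qquad \lambda_0=\tfrac12\sum (x_i\,dy_i-y_i\,dx_i).\tag{1}$$

In rank two we use Sullivan's theorem [Su]: *an oriented foliation of a closed 3-manifold without invariant transverse measure admits an exact 2-form which is positive on its leaves.*

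### 2.3. Approximately holomorphic sections

Let $Y$ have rank $2N$. Choose a compatible $J$ on $T_{\mathcal F}Y$ and a metric $g$ extending $d\lambda(\cdot,J\cdot)$. Let $\mathcal L^k$ be the trivial line bundle with connection $d-ik\lambda$. Let $E$ be a Hermitian bundle with connection. Norms are taken in the metric $kg$, and $\partial,\bar\partial$ are taken along the leaves.

A sequence of sections $s_k$ of $E\otimes\mathcal L^k$ is **approximately holomorphic** if $s_k$ and its derivatives are bounded, while $\bar\partial s_k$ and its derivatives are $O(k^{-1/2})$. It is **uniformly transverse** if there is $\eta>0$ such that, wherever $|s_k|<\eta$, the leafwise derivative has a right inverse of norm at most $1/\eta$. We omit the index $k$, which is always large.

The next theorem is the foliated version of the results of Donaldson and Auroux ([Do], [Au]).

**Theorem 2.2** ([IM], [MT1]). *Let $\delta>0$. Any approximately holomorphic sequence can be made uniformly transverse by adding an approximately holomorphic sequence of $C^1$ norm at most $\delta$. When $E=\mathrm{Hom}(\mathbb C^r,\mathbb C^c)$, it can be made uniformly transverse along the leaves to the stratification by rank.*

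We use the last assertion only when $c\ge r$ and $2(c-r+2)>N$. The matrices with a kernel of dimension at least two are then avoided. Hence the resulting section $\Phi$ has the following properties:

(a) its second smallest singular value is bounded below, uniformly in $k$;

(b) $(z,w)\mapsto\Phi(z)w$ is uniformly transverse on $Y\times\mathbb C^r$ at the points where $|w|=1$.

### 2.4. The Lefschetz theorem along the leaves

We need some variants of the main theorem of [MPP], so we include a proof.

**Lemma 2.3.** *Let $X$ be a compact foliated manifold whose boundary, possibly empty, is transverse to the leaves. Let $s$ be a section of a Hermitian bundle, transverse to zero along the leaves of $X$ and of $\partial X$, with zero set $Z$. Put $h=\log|s|^2$. Suppose that every leafwise critical point of $h$, and of $h|_{\partial X}$, has at least $m$ negative Hessian eigenvalues.*

*Then $Z\to X$ is leafwise $(m-1)$-connected. So is the inclusion of the boundary of a tube around $Z$ into the complement of that tube.*

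**Proof.** A leaf $L$ has bounded geometry. It therefore carries a proper function $\rho\ge0$ with bounded first and second derivatives. Let $F=h+\varepsilon\rho$, slightly perturbed to be Morse on $L\setminus Z$ and on its boundary.

For small $\varepsilon$, the critical points of $F$ lie close to the compact set of leafwise critical points of $h$. They therefore have index at least $m$. The same holds on the boundary.

On a sublevel set $\{F\leq b\}$, every point outside some compact subset of $L$ is close to $Z$, and there $|dF|\ge1$. Thus Morse theory applies. Each critical point either attaches a cell of dimension at least $m$ or, if it lies on the boundary, possibly changes nothing. For very negative $b$, the set $\{F\le b\}$ is a punctured tubular neighbourhood of $L\cap Z$, of variable radius. Both assertions follow. $\Box$

**Proposition 2.4.** *Let $s$ be approximately holomorphic and uniformly transverse. Its zero set $Z$ is a Poisson transversal with normal bundle $E$. If $Z$ has rank $2n$, both conclusions of Lemma 2.3 hold with $m=n+1$.*

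*The same is true of $\{s_0=s=0\}$ inside $\{s_0=0\}$, provided that $s_0$ and $s_0\oplus s$ are uniformly transverse.*

**Proof.** The leafwise tangent spaces of $Z$ are within $O(k^{-1/2})$ of complex subspaces, hence symplectic.

At a critical point of $h$ the leafwise derivative of $s$ is not onto, so $|s|\ge\eta$. The vectors $v$ with $\partial_vs\in\mathbb Cs$ form a complex subspace of dimension at least $n+1$. On this subspace the curvature formula gives
$$\mathrm{Hess}\,h(v,v)+\mathrm{Hess}\,h(Jv,Jv)=\big(-2+O(k^{-1/2})\big)|v|^2.\tag{2}$$
A real subspace of more than half the dimension contains a complex line. Hence the index is at least $n+1$.

On $\{s_0=0\}$ the Hessian acquires the additional term $dh(\mathrm{II})$, where $\mathrm{II}=-(\nabla s_0)^{-1}\nabla^2s_0$ is the second fundamental form. Since $\nabla\bar\partial s_0=O(k^{-1/2})$, this term contributes $O(k^{-1/2})$ to (2). The same argument applies. $\Box$

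## 3. Products and hypersurfaces

The purpose of this section is to increase the rank of an exact Poisson manifold while controlling its tangent bundle.

### 3.1. Product with a surface

The product symplectic form on $Y\times\Sigma$ is not exact. It can be replaced by a form resembling those of Bourgeois [Bo], in which the area of $\Sigma$ comes from a second-order term.

**Proposition 3.1.** *Let $Y$ be exact, of rank $2n>0$. For a closed surface $\Sigma$ of large genus, the product foliation of $Y\times\Sigma$ is exact. Its leafwise tangent bundle is $T_{\mathcal F}Y\oplus T\Sigma$.*

**Proof.** Write $\lambda=\sum_{j=1}^g u_j\,dv_j$ and $\omega=d\lambda$. Define functions $c_j$ by the leafwise identity
$$n\,du_j\wedge dv_j\wedge\omega^{n-1}=c_j\,\omega^n.$$
Then $\sum c_j=n$.

Let $\Sigma$ have genus $g$, with an area form $\Omega$ of total area one. Choose closed 1-forms $a_j,b_j$, supported in disjoint handles for different $j$, with $\int b_j\wedge a_j=1$. Choose $\beta_j$ with $d\beta_j=\Omega-b_j\wedge a_j$. Set
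$$\alpha=\sum(u_ja_j+v_jb_j),\qquad \beta=\sum c_j\beta_j,\qquad \lambda_t=\lambda+t\alpha+t^2\beta .$$
Along the leaves we have
$$\omega^n\wedge d\alpha=0,\qquad (d\alpha)^2=2\sum du_j\wedge dv_j\wedge b_j\wedge a_j.$$
Consequently
$$(d\lambda_t)^{n+1}=(n+1)t^2\,\omega^n\wedge\sum c_j\,(d\beta_j+b_j\wedge a_j)+O(t^3)=n(n+1)t^2\,\omega^n\wedge\Omega+O(t^3).$$
This is positive for small $t\neq0$. Finally, $d\lambda_t$ restricts to $\omega$ on $T_{\mathcal F}Y$, which gives the splitting. $\Box$

### 3.2. Hypersurfaces which trivialize line bundles

We write $S(H)$ for the circle bundle of a line bundle $H$.

**Proposition 3.2.** *Let $Y$ be exact, of rank $2n+2\geq6$. Let $H_0,\dots,H_m$ be line bundles whose tensor product is trivial. There is a Poisson transversal $Z$ of rank $2n$, with trivial normal bundle, such that*

*i) each $H_i$ is trivial on $Z$, and $Z\to Y$ is leafwise 1-connected;*

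*ii) if $m=1$, the inclusion lifts to a leafwise $(n-1)$-connected morphism $Z\to S(H_0)$.*

**Proof.** Apply Theorem 2.2 repeatedly, with smaller and smaller $\delta$. This gives sections $s_i$ of $H_i\otimes\mathcal L^k$ such that every partial sum $\bigoplus_{i\in I}s_i$ is uniformly transverse. Fix $k$. Since $\mathcal L$ is trivial, the product of the $s_i$ is a function. Put
$$Z=\{s_0s_1\cdots s_m=\varepsilon\}.$$

The logarithmic derivative of this function is $\sum\nabla s_i/s_i$ plus a bounded form. Take a convergent sequence of points of $Z$ with $\varepsilon\to0$, and let $I$ index the sections vanishing at the limit. After normalization, a subsequence of these derivatives tends to $\sum_{i\in I}a_i\nabla s_i$, with $a\neq0$. By uniform transversality, the $(1,0)$-part of this form is larger than its $(0,1)$-part. Its kernel is therefore symplectic. Hence $Z$ is a Poisson transversal for small $\varepsilon$. Its normal bundle is trivial, and $s_i$ trivializes $H_i$ on it.

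Let $Z_i=\{s_i=0\}$, and fix a leaf $L$. Remove from $Z_i\cap L$ thin tubes around the other hypersurfaces. By Proposition 2.4, what remains is connected and surjects onto $\pi_1(L)$. The manifold $Z\cap L$ contains a parallel copy of it.

Near a crossing, $Z\cap L$ has the local equation $\prod_{i\in I}z_i=\varepsilon$. This local model is connected and meets the copies indexed by $I$. Since each $Z_0\cap Z_i$ meets $L$, we obtain (i).

Suppose now that $m=1$, and let $D=Z_0\cap Z_1$. Then $Z$ is obtained by gluing the complements of tubes around $D$ in $Z_0$ and in $Z_1$ along $S(H_0)|_D$. By Proposition 2.4, both inclusions
$$S(H_0)|_D\to Z,\qquad S(H_0)|_D\to S(H_0)$$
are leafwise $(n-1)$-connected. The lift $s_0/|s_0|$ is compatible with them, which proves (ii). $\Box$

**Corollary 3.3.** *Let $K$ be exact, of rank two, and let $n\geq2$. There is a framed exact manifold of rank $2n$ with a leafwise 1-connected morphism to $K$.*

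**Proof.** Multiply $K$ successively by $n$ surfaces. The leafwise tangent bundle of the product is a sum of $n+1$ line bundles. Apply Proposition 3.2 to these bundles and to the inverse of their tensor product. $\Box$

### 3.3. Exact embeddings

An embedding $\iota\colon K\to Y$ is **exact** if it is a morphism and $\iota^*\lambda_Y-\lambda_K$ is exact.

**Lemma 3.4.** *Let $A\subset Y$ be a Poisson transversal with trivial normal bundle, of complex rank at least $4\dim K+2$. Every morphism $f\colon K\to A$ from an exact manifold $K$ is homotopic, along the leaves of $Y$, to an exact embedding.*

**Proof.** We may take $f$ smooth. Choose an embedding $(v_1,\dots,v_q)\colon K\to\mathbb R^q$, with $q=2\dim K+1$. Write
$$\lambda_K-f^*\lambda_A=\sum u_j\,dv_j.$$
Any square has an area-preserving immersion $\varphi$ into an arbitrarily small disc: squeeze it into a thin strip, and wind the strip around an annulus. In the model (1), take
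$$\iota=\big(f,\ \varphi(u_1,v_1),\dots,\varphi(u_q,v_q),\ \varepsilon v_1,\dots,\varepsilon v_q,\ 0,\dots,0\big).$$
The real coordinates $\varepsilon v_j$ make $\iota$ an embedding and contribute nothing to $\iota^*\lambda_0$. $\Box$

## 4. Realization of foliations

In this section we prove Theorem 1. The main point is the following assertion, for all $j\geq1$.

$(R_j)$ *There are framed exact manifolds of arbitrarily large rank with a leafwise $j$-connected morphism to $M$.*

To pass from $j$ to $j+1$, one has to add cells of dimension $j+1$ to the leaves. There are three steps.

1) *Spaces of discs*: the missing cells are interpreted as paths in a space of $j$-discs.

2) *Realization in dimension three*: these paths are realized by handles in a foliation by surfaces.

3) *Descent*: one returns from $j$-discs to points by $j$ amalgamations, following the fibrewise join construction which goes back to Ganea [Ga].

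### 4.1. Spaces of discs

Let $A\subset M$ be a closed submanifold transverse to $\mathcal F$. Put $P_0=M$. For $l\geq1$, let $P_l=P_l(A)$ be the space of continuous maps $(D^l,\partial D^l)\to(M,A)$ with image in a leaf. It contains $A$ as the set of constant maps.

The space $P_l$ is foliated by the classes of leafwise homotopy. Indeed, a disc has no holonomy. By Reeb's stability argument it can be **displaced** to the neighbouring leaves, with its boundary remaining in $A$, and every nearby disc is homotopic to a displaced one. The same applies to paths and homotopies in $P_l$. A map $K\to P_l$ is a morphism if its adjoint $K\times D^l\to M$ is one.

Since $D^l$ is the suspension of $D^{l-1}$, the space $P_l$ is the space of leafwise paths in $P_{l-1}$ with both ends in $A$. A morphism $K\to P_l$ thus has two **ends** $f_1,f_2\colon K\to A$. It also defines a map from their double mapping cylinder,
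$$C=A\cup_{f_1}(K\times[0,1])\cup_{f_2}A\longrightarrow P_{l-1}.$$

For the rest of §4.1, assume that $A\to M$ is leafwise $j$-connected, with $j\ge1$. Then $A\to P_l$ is leafwise $(j-l)$-connected for $l\le j$.

**Lemma 4.1.** *Let $1\leq l\le j$ and $e=j-l+1$. If $K\to P_l$ is leafwise $e$-connected, then so are its ends, and $C\to P_{l-1}$ is leafwise $(e+1)$-connected.*

**Proof.** Work over one leaf. The homotopy fibre $F$ of $A\to P_{l-1}$ is $(e-1)$-connected. It is also the fibre of each end $P_l\to A$, which gives the first assertion.

If $K$ were $P_l$ itself, the homotopy fibre of $C\to P_{l-1}$ would be the join $F*F$. This is $2e$-connected. Replacing $K$ by $P_l$ adds to $C$ only cells of dimension at least $e+2$. $\Box$

Call an inclusion $X\subset P$ **of finite type** if it has two properties. First, $X$ meets every leaf. Second, there is a compact set of leafwise paths with ends in $X$ which, together with the leafwise paths of $X$, generates all such paths up to homotopy with fixed ends.

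**Lemma 4.2.** *The inclusion $A\subset P_j$ is of finite type.*

**Proof.** Fix $i\le j$ and $R>0$. The leafwise $R$-Lipschitz maps $(I^i,\partial I^i)\to(M,A)$ form a compact set. Each can be deformed into $A$, relative to its boundary, by a Lipschitz homotopy. Displacing this homotopy and interpolating along short geodesics gives homotopies for all nearby maps, with a common Lipschitz bound. By compactness, one bound $R'$ serves for the whole set.

Now take a Lipschitz map $(I^{j+1},\partial I^{j+1})\to(L,L\cap A)$. Subdivide the domain into cubes so small that, after rescaling each to unit size, the map is 1-Lipschitz. Deform the $j$-skeleton into $A$, one dimension at a time, using the homotopies just obtained. Extend each deformation over the higher cubes by a fixed Lipschitz retraction.

The resulting map is $R_0$-Lipschitz on every cube, with $R_0$ independent of the original map and of the leaf. Thus $\pi_{j+1}(L,L\cap A)$ is generated by $R_0$-Lipschitz discs, transported along paths in $A$. These discs form the required compact set of paths in $P_j$. $\Box$

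### 4.2. Realization in dimension three

The following construction is in the spirit of Meigniez's elimination of Morse singularities along transverse arcs [Me].

**Proposition 4.3.** *Let $X\subset P$ be either $M\subset M$ or $A\subset P_j$. Suppose that $X$ has no invariant transverse measure. Then there is an exact manifold $K$ of rank two with a leafwise 1-connected morphism $K\to P$.*

**Proof.** Since $X$ has no compact leaf, there is a finite union $T\subset X$ of closed transversals meeting every leaf. Each point of $X$ is joined to $T$ by a leafwise path of bounded length. As $X\subset P$ is of finite type, the leafwise paths of $P$ with ends in $T$ are generated by a compact set.

By displacement we obtain finitely many families of paths $b_i(t)$, $t\in[-2,2]$, whose ends run through short arcs of $T$. We choose them so that the paths $b_i(t)$ with $|t|<1$ already generate.

*Attaching the handles.* Map $S^2\times T$ to $P$ by projection to $T$. Lift the ends of the families $b_i$ to vertical arcs $a_i(t),a'_i(t)$ over distinct points of $S^2$. For $|t|\le1$, remove small leafwise discs around $a_i(t)$ and $a_i'(t)$. Join their boundaries by an annulus, respecting orientations, and map this annulus to $P$ through $b_i(t)$.

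The resulting 3-manifold has boundary at the levels $t=\pm1$. Let $N$ be its interior, and $\psi\colon N\to P$ the morphism obtained. Each punctured sphere is connected, and each generator is carried by an annulus. Hence:

$(*)$ *every leafwise path from $\psi(x)$ to $\psi(y)$ is homotopic to the image of a leafwise path from $x$ to $y$.*

*Closing up the families.* Apply $(*)$ to $b_i(3/2)$ and displace. For $t$ near $3/2$, the path $b_i(t)$ is homotopic to $\psi\circ w_t$, where $w_t$ is a leafwise path in $N$ from $a_i(t)$ to $a_i'(t)$.

As $t$ crosses a short interval around $3/2$, slide the second end back along $w_t$ until it reaches the first. At the same time, deform $b_i(t)$ to the constant path. Do the same near $t=-3/2$, with $t$ decreasing. Then let the two ends travel together around the rest of the vertical circle containing $a_i$, joined by the constant path.

The family $b_i$ is now parametrized by a circle. Outside $[-1,1]$ its ends describe transverse arcs in $N$. A small perturbation along the leaves makes all these arcs embedded and disjoint.

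Deform $\psi$ to be constant on very small leafwise discs centred on these arcs. Replace each pair of discs by an annulus as before, adjusting the radii near $t=\pm1$ to match the handles already attached. This gives a closed foliated 3-manifold $K$, with oriented leaves, and a morphism $K\to P$.

Leafwise paths can avoid the small discs, so $(*)$ still holds for $K$. Thus $K\to P$ is leafwise 1-connected. An invariant transverse measure on $K$ would then induce a non-zero measure on $T$ invariant under the holonomy of $X$. There is none, so $K$ is exact by Sullivan's theorem. $\Box$

### 4.3. Descent and proof of Theorem 1

Proposition 4.3 for $M\subset M$, followed by Corollary 3.3, proves $(R_1)$.

Assume $(R_j)$. Choose any $n_0\geq j+3$, and put
$$n_l=2(n_{l-1}+1)\quad(1\le l\le j),\qquad m=8n_j+6.$$
By $(R_j)$ there is a framed exact manifold $A_0$, of rank at least $2jm+2j$, with a leafwise $j$-connected morphism to $M$. We may replace $M$ by $M\times S^q$ with $q$ large, since the projection to $M$ is leafwise $q$-connected. We may therefore suppose that $A_0$ is embedded in $M$.

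Applying Proposition 2.4 to the trivial bundle of rank $m$ gives framed Poisson transversals
$$A_j\subset A_{j-1}\subset\dots\subset A_0.$$
Each has trivial normal bundle of rank $m$ in the next, and each inclusion is leafwise $j$-connected. It follows that $P_l(A_l)\to P_l(A_{l-1})$ is leafwise $(j-l+1)$-connected.

We construct, for $l=j,\dots,0$, a framed exact manifold $K_l$ of rank $2n_l$ with a leafwise $(j-l+1)$-connected morphism
$$K_l\longrightarrow P_l(A_l).$$
For $l=j$ it is provided by Proposition 4.3 and Corollary 3.3.

Suppose that $K_l$ is constructed, with $l\geq1$, and put $e=j-l+1$. View it as mapping to $P_l(A_{l-1})$. By Lemma 4.1, its ends are leafwise $e$-connected, and their double mapping cylinder $C$ has a leafwise $(e+1)$-connected map to $P_{l-1}(A_{l-1})$.

The ends take values in $A_l$. By Lemma 3.4 they are homotopic to exact embeddings into $A_{l-1}$. The amalgamation theorem (Theorem 6.1 below, with $n=n_{l-1}+1$) now gives a framed exact manifold $K_{l-1}$ of rank $2n_{l-1}$, with a leafwise $(e+1)$-connected morphism to $C$. This completes the descent. The morphism $K_0\to M$ proves $(R_{j+1})$.

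Finally, let $f\colon Y\to M$ be given by $(R_n)$, with $Y$ of large rank $2N$. Choose a bundle $E$ of rank $N-n$ on $M$ such that $E\oplus\xi$ is trivial. Let $Z\subset Y$ be the zero set given by Proposition 2.4 for $f^*E$. It has rank $2n$, its inclusion is leafwise $n$-connected, and $T_{\mathcal F}Z\oplus f^*E$ is stably trivial. This proves Theorem 1. $\Box$

### 4.4. Proof of the corollaries

By Meigniez [Me], $S^5$ has a smooth foliation with all leaves dense. An invariant transverse measure would have full support. It would then define a class in $H^1(S^5;\mathbb R)$ which is positive on a closed transversal. So there is no such measure.

Let $X$ be the boundary of a regular neighbourhood of $B$ in a Euclidean space of large dimension. The retraction $X\to B$ is $n$-connected. The preceding argument applies equally to any odd sphere $S^q$ with $q\geq5$, and we take $q>n$. Apply Theorem 1 to $X\times S^q$, with the foliation pulled back from the sphere. Lemma 2.1 then gives Corollary 2.

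Corollary 3 follows from Theorem 1 and §2.1, since a Morita equivalence transports invariant transverse measures. $\Box$

## 5. Almost contact manifolds

The aim of this section is to prove Theorem 4. An iterated open book presents $M$ as a union of flat bundles over the strata of the flag $S^1\subset S^3\subset\dots\subset S^{2n+1}$. We replace this flag by a flag of exact Poisson manifolds.

### 5.1. The two flags

By [BEM], $\xi$ is homotopic to a contact structure. Every closed contact manifold is supported by an open book with Weinstein pages and exact symplectic monodromy ([Gi], [BHH]). Put $B_0=M$, and let $B_{i+1}$ be the binding of such an open book on $B_i$. Denote the page by $V_i$ and the monodromy by $\psi_i$. Then $V_n$ is finite and $B_{n+1}$ is empty. The pair $(V_i,\partial V_i)$ has cells only in dimensions at least $n-i$.

By Corollary 2 there is a framed, exact, $(n-1)$-connected manifold $Y_n$ of rank $2n$. Proposition 2.4 gives a flag
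$$Y_0\subset Y_1\subset\dots\subset Y_n,$$
where $Y_{i-1}$ is the zero set of a function $s_i\colon Y_i\to\mathbb C$. Each $Y_i$ is $(i-1)$-connected, by Lemma 2.1. It inherits a framing from that of $Y_n$ and from the differentials of these functions.

For $i\geq1$, let $Y_i^\circ$ be the complement of a tube $Y_{i-1}\times D^2$. Let $\theta_i\colon Y_i^\circ\to S^1$ be $\arg s_i$, deformed to equal the angular coordinate near the tube. Put $Y_0^\circ=Y_0$. Let $\theta_0$ have degree one on one component of $Y_0$ and be constant on the others.

Fix $y_0\in Y_0$. Define
$$\Delta_0=\mu_0=\{y_0\},\qquad \Delta_i=\Delta_{i-1}\times D^2\subset Y_i,\qquad \mu_i=\Delta_{i-1}\times S^1\subset Y_i^\circ .$$

**Lemma 5.1.** *The pair $(Y_i^\circ,\mu_i)$ is $(i-1)$-connected.*

**Proof.** This is clear for $i\leq1$. For $i\ge2$, the inclusion $Y_{i-1}\times S^1\to Y_i^\circ$ is $(i-1)$-connected by Proposition 2.4 and Lemma 2.1. The meridian is therefore central in $\pi_1(Y_i^\circ)$. It also normally generates this group, so it generates it. This settles $i=2$.

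For $i\ge3$, the group is infinite cyclic and the pair is $(i-2)$-connected. Its next homotopy group is a quotient of $\pi_{i-1}(Y_{i-1})$, on which the meridian acts trivially. By Hurewicz it equals $H_{i-1}(Y_i^\circ)$. This group vanishes, by the exact sequence
$$0=H_{i-2}(Y_{i-1})\longrightarrow H_{i-1}(Y_i^\circ)\longrightarrow H_{i-1}(Y_i)=0.\qquad\Box$$

### 5.2. Construction of the Poisson structure

The mapping torus of $\psi_i$ carries a 1-form $\lambda_{\psi_i}$ which equals the Liouville form near the boundary. Its differential is the flat extension of the symplectic form of $V_i$. Let $Q_i\to Y_i^\circ$ be the pull-back of this mapping torus by $\theta_i$. Give it the form
$$\lambda_{\psi_i}+\kappa\,\lambda_{Y_i},$$
where $\kappa>0$ is a large constant. Along the leaves, the differential is locally a product of symplectic forms.

Suppose that $Q_0,\dots,Q_{i-1}$ have been glued together. Assume that the boundary is $B_i\times Y_{i-1}$, and that a collar is the product of $Y_{i-1}$ with a piece of the symplectization of $B_i$. This holds for $i=1$.

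By the standard description of the contact structure of an open book, the positive end of that symplectization is the end of the following Liouville manifold $O_i$. It is the union of the mapping torus of the completed page, placed over the circles $|z|=\mathrm{const}$ of large radius, and of the product of $\mathbb C$ with the end of the completed page. Its Liouville form is $\lambda_{\psi_i}+\lambda_0(z)$.

Prolong the collar inside $O_i\times Y_{i-1}$. Cut it off along $|z|=R_i$ and along the boundary of a large copy of $V_i$. The radius $R_i$ and the size of this copy depend only on the open books. Hence, for large $\kappa$, the model (1) for $(Y_i,\kappa\lambda_{Y_i})$ contains $Y_{i-1}\times\{|z|\le R_i+1\}$.

We can therefore glue $Q_i$ along the face $|z|=R_i$, and the 1-forms agree there. The other face joins $\partial V_i\times Y_i^\circ$ to form the new boundary $B_{i+1}\times Y_i$, with a collar of the required kind. At the last step we obtain an exact Poisson manifold
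$$Z=Q_0\cup\dots\cup Q_n.$$

### 5.3. The map of degree one

Let $\bar B_i$ be the mapping torus of $\psi_i$, with $\partial V_i\times S^1$ collapsed onto $\partial V_i=B_{i+1}$. The natural map $B_i\to\bar B_i$ is a homotopy equivalence. The bundle $TV_i$ descends to $\bar B_i$. Since $TO_i=TV_i\oplus\mathbb C$, it is stably the contact bundle $\xi_i$ of $B_i$.

The manifold $N_i=Q_i\cup\dots\cup Q_n$ has boundary $B_i\times Y_{i-1}$. By descending induction, define
$$f_i\colon N_i\to\bar B_i\simeq B_i$$
as the bundle map on $Q_i$ and as $f_{i+1}$ on $N_{i+1}$. After a homotopy, it is the projection on the boundary.

On $Q_i$ the leafwise tangent bundle is $TV_i\oplus T_{\mathcal F}Y_i$. The framings of the $Y_i$ are compatible with the tubes. So the same induction identifies $T_{\mathcal F}N_i$ stably with $f_i^*\xi_i$. The map $f=f_0\colon Z\to M$ is thus tangential, and its degree is that of $\theta_0$, namely one.

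Let $W\subset Z$ be the fibre of $Q_0$ over $y_0$. It meets $Q_i$ in the part lying over $\mu_i$. Attach $Q_n,\dots,Q_0$ to $W$ in this order. The piece $Q_i$ is attached along
$$Q_i|_{\mu_i}\cup(\partial V_i\times Y_i^\circ).$$
By Lemma 5.1 this adds only cells of dimension at least $(n-i)+i=n$. So $W\to Z$ is $(n-1)$-connected.

On the other hand, $f|_W$ is the inclusion of a page into $M$, which is $n$-connected. Therefore $f$ is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. This proves Theorem 4. $\Box$

## 6. Amalgamation of exact Poisson manifolds

It remains to prove the result used in §4.3.

**Theorem 6.1.** *Let $e\geq1$, $n\ge e+3$ and $r\geq2n+2$. Let $K$ and $Y$ be framed exact manifolds of ranks $4n$ and $4n+2r$. Let $\iota_1,\iota_2\colon K\to Y$ be leafwise $e$-connected exact embeddings, with double mapping cylinder $C$. Then there is a framed exact manifold of rank $2n-2$ with a leafwise $(e+1)$-connected morphism to $C$.*

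In each copy of $Y$ we construct a Poisson transversal which meets $K$ along a hypersurface of that transversal. We arrange that the two hypersurfaces are the same, and sum the transversals along it. The sum has one unwanted class of degree two, which is then removed by Proposition 3.2.

### 6.1. The two branches

Fix framings of $K$ and $Y$. Since $2r>\dim K$, they determine trivializations of the normal bundles of $\iota_1$ and $\iota_2$. In each copy of $Y$, use the corresponding model (1), with coordinates $(z,v)\in K\times\mathbb C^r$. Take $J$ and the metric to be products there, and put $w=\sqrt k\,v$.

Let $c=n+r$. Theorem 2.2, applied to $K$, gives a section $\Phi$ of $\mathrm{Hom}(\mathbb C^r,\mathbb C^c)\otimes\mathcal L^k$ satisfying (a) and (b). Its degeneracy locus
$$\widetilde K=\{z:\ker\Phi(z)\ne0\}$$
has complex codimension $n+1$ and approximately complex tangent spaces. It is thus a Poisson transversal of rank $2n-2$. It carries the line bundle $\ell=\ker\Phi$.

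On the $i$-th copy of $Y$, consider
$$s(z,w)=e^{-|w|^2/4}\,\Phi(z)w,$$
cut off at a fixed value of $|v|$. The Gaussian is holomorphic for the connection $d-ik\lambda_0$, and the cut-off error is exponentially small. So $s$ is an approximately holomorphic section of $\mathbb C^c\otimes\mathcal L^k$.

By (b), $s$ is uniformly transverse on the shell $\frac14\le|w|\le1$. Its radial derivative there is a bounded multiple of $s$. Hence it is also uniformly transverse along each hypersurface $|w|=\mathrm{const}$ of the shell.

Choose $\delta$ small compared with these transversality constants. By Theorem 2.2, there is $\sigma$ of $C^1$ norm at most $\delta$ such that $s'=s+\sigma$ is uniformly transverse on all of $Y$. Let $\rho$ be a function of $|w|$, equal to $0$ for $|w|\le\frac12$ and to $1$ for $|w|\ge1$, and extend it by $1$. Define
$$Z_i=\overline{\{s+\rho\sigma=0\}\setminus K}.$$

This is a Poisson transversal of rank $2n$, as one checks in three regions.

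- Outside $\{|w|<1\}$, it is the zero set of $s'$.
- On $\frac12\le|w|\le1$, its defining section is $C^1$-close to $s$.
- On $|w|\le\frac12$, it is the disc bundle of $\ell$ over $\widetilde K$. Its tangent spaces are approximately complex, because by (a) the restriction of $\Phi$ to $\ell^\perp$ has a bounded left inverse.

Let $Z_i^\circ$ be $Z_i$ with the part $|w|<\frac14$ removed. Its boundary is $S(\ell)$.

**Lemma 6.2.** *The morphisms $Z_i^\circ\to Y$ and $S(\ell)\to K$ are leafwise $(n-1)$-connected.*

**Proof.** Let $X=Y\setminus\{|w|<1\}$, so that $\partial X=K\times S^{2r-1}$. Put $h=\log|s'|^2$. By (2), the interior critical points of $h$ have index at least $n+1$.

At a critical point of $h|_{\partial X}$, the norm $|s'|$ is bounded below independently of $\delta$ and $k$. At $|w|=1$, the radial derivative of $\log|s|^2$ equals $2/|w|-|w|=1$. For small $\delta$ we therefore have $dh=\mu\,d|w|^2$ along the leaf, with $\mu>0$.

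The Hessian of the restriction is then
$$\mathrm{Hess}\,h-\mu\,\mathrm{Hess}\,|w|^2\ \le\ \mathrm{Hess}\,h.$$
Apply (2) inside the complex tangent space of $\partial X$. This loses at most one complex dimension, so the index is at least $n$.

Lemma 2.3 applies with $m=n$, both to $X$ and to $\partial X$. The zero set in $X$ is $Z_i^\circ$ minus a collar, and the zero set in $\partial X$ is isotopic to $S(\ell)$. Finally, $X\to Y$ and $\partial X\to K$ are leafwise $(2r-1)$-connected. $\Box$

### 6.2. The sum

Consider
$$\mathcal N=\{(z,x,y):z\in\widetilde K,\ x,y\in\ell_z\}\subset K\times\mathbb C^r\times\mathbb C^r,$$
with the form $\lambda_K+\lambda_0(x)+\lambda_0(y)$. Near $\widetilde K$, the axes $\{y=0\}$ and $\{x=0\}$ are identified with $Z_1$ and $Z_2$, together with their 1-forms.

Apply Proposition 2.4 on $\widetilde K$ to the bundle $\ell^{\otimes2}$. This gives a section $\tau$ with zero set $D$, such that $|\bar\partial\tau|<|\partial\tau|$ along $D$. Let $\chi$ be a cut-off function of $|x|^2+|y|^2$, equal to $1$ near zero. Its support is taken inside the radius of the discs removed from the $Z_i$. Replace the union of the two disc bundles by the **neck**
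$$N=\{x\otimes y=\varepsilon\,\chi\,\tau(z)\}\subset\mathcal N.$$
Near its boundary, $N$ coincides with the axes. We obtain a closed manifold
$$Z=Z_1^\circ\cup N\cup Z_2^\circ$$
with a globally defined 1-form.

**Lemma 6.3.** *For small $\varepsilon$, $Z$ is an exact Poisson manifold of rank $2n$, and $N\to\widetilde K$ is leafwise $(n-2)$-connected.*

**Proof.** Take a convergent sequence of points of $N$ with $\varepsilon\to0$. If the limit is not on the zero section, the leafwise tangent spaces converge to that of an axis, which is symplectic.

Otherwise, divide the derivative of the equation by $|x|+|y|+\varepsilon$. A subsequence tends to
$$a_1\nabla x+a_2\nabla y+a_3\nabla\tau,\qquad (a_1,a_2,a_3)\ne0.$$
If $\tau\neq0$ at the limit, then $\varepsilon=|x||y|/|\tau|$, and so $a_3=0$. In every case the $(1,0)$-part of the limit form is larger than its $(0,1)$-part. Its kernel is therefore symplectic. This proves the first assertion.

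The neck retracts by deformation onto $\{|x|=|y|\}$. This space is a circle bundle over $\widetilde K$ with the fibres over $D$ collapsed. By Proposition 2.4, the complement of a tube around $D$ is leafwise $(n-2)$-connected relative to its boundary. The same then holds for the circle bundle over this complement. Hence $D\to N$ and $D\to\widetilde K$ are both leafwise $(n-2)$-connected, which gives the second assertion. $\Box$

### 6.3. Homotopy type of the circle bundle

The pull-back of $\ell$ to $N$ is trivialized by $x$ on one end and by $y$ on the other. Extend it trivially over $Z_1^\circ$ and $Z_2^\circ$. This defines a line bundle $H$ on $Z$.

**Lemma 6.4.** *There is a leafwise $(e+1)$-connected morphism $S(H)\to C$.*

**Proof.** The manifold $S(H)$ is the union of the two pieces $Z_i^\circ\times S^1$ and of $S(H)|_N$, glued along two copies of $S(\ell)\times S^1$. By Lemmas 6.2 and 6.3, the maps
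$$Z_i^\circ\times S^1\to Y\times S^1,\qquad S(\ell)\times S^1\to K\times S^1,\qquad S(H)|_N\to S(\ell)\to K$$
are leafwise $(n-2)$-connected. They are compatible once the tubes in $Y$ have been retracted onto $K$. They therefore define a leafwise $(n-2)$-connected morphism from $S(H)$ to the homotopy colimit $C'$ of
$$Y\times S^1\longleftarrow K\times S^1\longrightarrow K\longleftarrow K\times S^1\longrightarrow Y\times S^1 .$$

A point of $S^1$ gives an inclusion $C\to C'$, and forgetting $S^1$ gives a retraction. Up to homotopy, the leaves of $C'$ are obtained from those of $C$ by attaching products of a cell of $(Y,K)$ with the 1-cell of $S^1$. These cells have dimension at least $e+2$. So the retraction is leafwise $(e+2)$-connected. Since $n-2\ge e+1$, the lemma follows. $\Box$

### 6.4. The framing

**Lemma 6.5.** *The pull-back of $T_{\mathcal F}Z$ to $S(H)$ is stably trivial.*

**Proof.** The piece $Z_i^\circ$ is a transverse zero set of $c$ functions on the framed manifold $Y$. It is therefore framed.

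For the neck, let $U$ be the total space of $\mathcal O(-1)\oplus\mathcal O(-1)$ over $\mathbb{CP}^{r-1}$. Its points are the triples $(\ell,x,y)$ with $x,y\in\ell$. Then $N$ is the transverse zero set in $K\times U$ of the equations
$$\Phi(z)|_\ell=0,\qquad x\otimes y=\varepsilon\chi\tau .$$
The first equation defines $\mathcal N$, with approximately complex tangent spaces. The second defines a symplectic hypersurface of $\mathcal N$. Using the framing of $K$, we get a stable complex isomorphism
$$T_{\mathcal F}N\ \cong\ TU-\mathrm{Hom}(\ell,\mathbb C^c)-\ell^{\otimes2}.$$
By the Euler sequence, the right-hand side is a combination of powers of $\ell$. The tautological unit vector of $\ell$ thus frames it over $S(H)|_N$.

It remains to compare the framings on the ends. Near the first end, the map $(\ell,x,y)\mapsto(x,y/x)$ identifies $U$ with $(\mathbb C^r\setminus0)\times\mathbb C$. It turns the equations into $\Phi(z)x=0$ and $y/x=0$. This is the presentation which frames $Z_1^\circ$, and the normal bundle of $K$ was trivialized compatibly with the framings.

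The change of coordinates and of equations does not involve $z$. So on $S(\ell)\times S^1$ the two framings differ by a map which factors through $S^{2r-1}\times S^1$. Since $\dim S(\ell)=2n<2r-1$, this map is homotopic to a function of the last coordinate alone. It can therefore be absorbed into the framing over $Z_1^\circ\times S^1$. The second end is treated in the same way. $\Box$

Apply Proposition 3.2 to $Z$ and the bundles $H$, $H^{-1}$. We obtain an exact manifold $Z'\subset Z$ of rank $2n-2$, with trivial normal bundle, and a leafwise $(n-2)$-connected lift $Z'\to S(H)$. By Lemma 6.5, $Z'$ is framed. By Lemma 6.4, it has a leafwise $(e+1)$-connected morphism to $C$. This proves Theorem 6.1. $\Box$
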